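\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1. }\em}{\smallskip}

\newcommand{\SPACE}{\mathsf{SPACE}}
\newcommand{\RTIME}{\mathsf{RTIME}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\flip}{\mathrm{flip}}
\newcommand{\state}{\mathrm{state}}
\newcommand{\init}{\mathrm{init}}
\newcommand{\Far}{\mathrm{Far}}
\newcommand{\Enc}{\mathrm{Enc}}

\title{Simulating Random-Access Time With Two-Thirds-Power Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

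\begin{document}
\maketitle

\begin{abstract}
Williams [STOC 2025] simulated time-$t$ multitape Turing machines in space $O(\sqrt{t\log t})$, and asked whether any polynomial saving is possible once the machine has random access. We answer yes. Time $t$ on a random-access Turing machine fits in space $O((t^2\log t)^{1/3})$, and time $t$ on a word RAM with logarithmic word size fits in space $O(t^{2/3}\log t)$. Earlier simulations of random-access models saved only a logarithmic factor. As a consequence, some linear-space problems need $n^{3/2-\eps}$ time on a word RAM.

A machine that makes $J$ random-access jumps is simulated in space $O(\sqrt{t\log t}+(tJ\log^2t)^{1/3})$, which is Williams's theorem when $J=0$. For $d$-dimensional tapes we lower his exponent $d/(d+1)$ to $(2d-1)/(3d-1)$. For ordinary one-dimensional tapes we match his bound and do not improve it.

The simulation guesses the memory access pattern a short piece at a time, inside the procedure of Cook and Mertz [STOC 2024]. It uses an order of summation from OpenAI's recent simulation of one-tape machines.
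\end{abstract}

\section{Introduction}

How much memory is needed to reproduce the answer of a fast algorithm? For half a century, the best general answer was that $t$ steps can be reproduced in $O(t/\log t)$ space. Hopcroft, Paul, and Valiant~\cite{HPV77} proved this for multitape Turing machines, and their bound was carried over to logarithmic-cost RAMs and pointer machines~\cite{PR81,HLMW86}. In 2025, Williams~\cite{Wil25} lowered the multitape bound to $O(\sqrt{t\log t})$.

His proof relies on the slow movement of tape heads, so it does not cover the random-access models in which algorithms are usually analyzed. Converting to a multitape machine first does not help. The known conversions essentially square the running time, which cancels the square root, and there is relativized evidence that this overhead is necessary~\cite{CW26}. Williams asked whether time-$t$ random-access Turing machines can be simulated in space $O(t^{1-\eps})$ for some $\eps>0$~\cite[Section~5]{Wil25}.

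In this paper we show that they can, for every $\eps<1/3$. Write $\RTIME[t(n)]$ for the languages decided in $O(t(n))$ steps by random-access Turing machines, and $\SPACE[s(n)]$ for those decided with $O(s(n))$ bits of work space. The models are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
If $t(n)\ge n$, then $\RTIME[t(n)]\subseteq\SPACE[(t(n)^2\log t(n))^{1/3}]$.
\end{theorem}

The same exponent holds for machines that operate on whole words.

\begin{theorem}\label{thm:word}
If $t(n)\ge n$, then every language decided in time $t$ by a word RAM with word size $w$ is in $\SPACE[t^{2/3}(w+\log t)]$.
\end{theorem}

Neither theorem assumes anything about the pattern of memory accesses. Combining them with the space hierarchy theorem gives a polynomial separation of space from RAM time.

\begin{corollary}\label{cor:lb}
Let $s(n)\ge n$ be space constructible. If $t=o(s^{3/2}/\sqrt{\log s})$, then $\SPACE[s]\not\subseteq\RTIME[t]$. If $t=o((s/\log s)^{3/2})$, then some language in $\SPACE[s]$ is not decided in time $O(t)$ by any word RAM with word size $O(\log s)$.
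\end{corollary}

They also give small-space algorithms for problems whose fast algorithms follow pointers. One example is the evaluation of circuits with feedback (Section~\ref{sec:bp}).

\begin{corollary}\label{cor:bp}
A cyclic circuit of size $s$ on at most $s$ variables has an equivalent branching program of size $2^{s^{2/3}\poly(\log s)}$.
\end{corollary}

The space bound improves as the machine uses less random access. The next statement contains Williams's main theorem as the case $J=0$.

\begin{theorem}\label{thm:jumps}
If $t(n)\ge n$, then every language decided by a random-access Turing machine in time $t(n)$ with at most $J(n)$ jumps is in $\SPACE[\sqrt{t\log t}+(tJ\log^2t)^{1/3}]$.
\end{theorem}

For $d$-dimensional tapes, Williams obtained space $O((t\log t)^{d/(d+1)})$~\cite[Theorem~1.5]{Wil25}. We lower the exponent for every $d\ge2$.

\begin{theorem}\label{thm:dim}
Fix $d\ge1$. If $t(n)\ge n$, then every language decided in time $t$ by a multitape Turing machine with $d$-dimensional tapes is in $\SPACE[(t^{2d-1}\log^d t)^{1/(3d-1)}]$.
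\end{theorem}

The exponent drops from $2/3$ to $3/5$ in two dimensions, and from $3/4$ to $5/8$ in three. It stays below $2/3$ in all dimensions, whereas $d/(d+1)$ tends to $1$.

\begin{remark}[What is not improved]
For one-dimensional tapes without jumps, Theorems~\ref{thm:jumps} and~\ref{thm:dim} give $O(\sqrt{t\log t})$, the same bound as~\cite{Wil25}. We do not lower it. Our improvement is in the range of machines covered, and in the exponent for $d\ge2$.
\end{remark}

\subsection{Intuition}

Williams cuts a computation into blocks of $b$ steps and views each block as a function of a constant number of earlier blocks. The procedure of Cook and Mertz~\cite{CM24} evaluates such a system recursively. It uses $O(b)$ bits shared by all levels of the recursion, plus $O(\log t)$ private bits per level.

Random access causes two difficulties. First, one block may read data written in many earlier blocks. Second, addresses are chosen adaptively, so the access pattern can carry about $t$ bits of information. It is too long to guess at the outset.

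We handle the first difficulty by recording each write as a \emph{flip}, the XOR of the old and new contents. A cell then holds its initial content XORed with all flips ever applied to it. The contents of any given list of cells can therefore be accumulated in one register, visiting the earlier parts of the computation one at a time.

For the second difficulty we use two time scales: short \emph{phases} of $\ell$ steps, grouped into \emph{epochs} of $b$ steps. We maintain a log of the current epoch. To extend it by one phase, we guess the cells that the phase will touch, gather their contents from the logs of earlier epochs, and simulate. A wrong guess is detected and yields the zero string. The extended log is thus the XOR of the results over all guesses.

So far nothing has been saved, since the recursion has $t/\ell$ levels and each seems to hold a guess of about $\ell$ bits. Here we use an idea from OpenAI's one-tape simulation~\cite{Ope26}. The current log does not depend on the guess, so the recursive call for it can be made \emph{outside} the loop over guesses. A guess then stays on the stack only during a call to an earlier epoch, and at most $t/b$ such calls are nested. Up to logarithmic factors, the space is
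\[
b+\frac t\ell+\frac tb\cdot\ell ,
\]
which is $O(t^{2/3})$ for $\ell=t^{1/3}$ and $b=t^{2/3}$. When the machine has some locality, a shorter guess suffices to name a set of at most $b$ cells containing the ones touched. This gives Theorems~\ref{thm:jumps} and~\ref{thm:dim}.

\paragraph{Organization.} Section~\ref{sec:prelim} defines the models and states the evaluation theorem that we use. Section~\ref{sec:main} proves Theorem~\ref{thm:word} as a warm-up, and then a general simulation from which Theorems~\ref{thm:main}, \ref{thm:jumps}, and~\ref{thm:dim} follow. Section~\ref{sec:cons} proves the corollaries, and Section~\ref{sec:disc} lists open questions. Appendix~\ref{app} proves the evaluation theorem.

\section{Preliminaries}\label{sec:prelim}

All machines are deterministic. Our simulators have a read-only input, and their work space is measured in bits. Logarithms are in base two.

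\paragraph{Random-Access Turing Machines.} These are multitape Turing machines in which each tape has a companion \emph{index tape}. Besides making ordinary moves, the machine may \emph{jump}: in one step, it moves a head to the cell whose number is written on the corresponding index tape. Index tapes need not be erased after a jump. As usual, a machine running in time $t(n)$ has index tapes of length $O(\log t(n))$. The input starts on the first tape.

\paragraph{Word RAMs.} A word RAM has a constant number of $w$-bit registers and a memory of $2^w$ words. The word size $w=w(n)\ge\log n$ is computable in space $O(w)$. We allow any fixed set of instructions computable in space $O(w)$. Initially the memory holds the input, one symbol per word, followed by zeros. We write $\init(a)$ for the initial word at address $a$.

The \emph{state} consists of the registers and the program counter, and has $O(w)$ bits. At a constant cost in time, we assume that each step reads one word, at an address determined by the state, and then overwrites that word and updates the state. Steps taken after halting change nothing.

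\paragraph{Guessing Recurrences.} We will reduce simulation to the following problem. Fix integers $P\ge K\ge1$, $\beta\ge2$, and $g\ge1$. For $1\le p\le P$, let $\Far(p)$ be the set of positive multiples of $K$ that are smaller than $p$. A \emph{guessing recurrence} consists of strings $v_0,\dots,v_P\in\bits^\beta$ and total functions
\[
G_\gamma:\bits^\beta\to\bits^\beta,\qquad
F_{p,\gamma}:\bits^\beta\times\bits^\beta\to\bits^\beta
\qquad(\gamma\in\bits^g,\ 1\le p\le P)
\]
such that, for all $1\le p\le P$,
\begin{equation}\label{eq:rec}
v_p=\bigoplus_{\gamma\in\bits^g}F_{p,\gamma}(v_{p-1},W_{p,\gamma}),
\qquad\text{where}\qquad
W_{p,\gamma}=\bigoplus_{u\in\Far(p)}G_\gamma(v_u).
\end{equation}
An empty XOR is $0^\beta$. We call $\gamma$ the \emph{guess}.

\begin{theorem}\label{thm:eval}
Suppose that $v_0$ and the functions $G_\gamma$ and $F_{p,\gamma}$ can be computed uniformly in space $\Lambda$, given read-only access to the input, the parameters, $p$, $\gamma$, and their arguments. Then $v_P$ can be computed in space
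\[
O\big(\Lambda+\beta+P\log(\beta P)+\lceil P/K\rceil\, g\big).
\]
\end{theorem}

The point is that we pay for $\lceil P/K\rceil$ guesses, although the recursion has depth $P$. Theorem~\ref{thm:eval} is a variant of the weighted-path evaluation lemma of~\cite[Section~2]{Ope26}. Appendix~\ref{app} gives a complete proof.

\subsection{More Related Work}

The closest earlier work is~\cite{Ope26}, which simulates machines with one writable one-dimensional tape and one head in space $t^{2/5}\poly(\log t)$. It has two time scales, guesses the short messages passed between tape blocks, and keeps each guess out of the recursive calls for the current history. We take this scheme, and its accounting along recursion paths, from that paper. The evaluator there multiplies one consistency test per tape block and loses polylogarithmic factors. Ours accumulates a list of cell contents by XOR, and uses the packing of~\cite{CM24,Gol24} to avoid the loss. Our main contribution is the reduction in Section~\ref{sec:main}, which applies the scheme to arbitrary memory access by way of flips and covers. Guessing head movements and checking the guess during evaluation is already part of~\cite{Wil25}.

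The abstract of Williams's MFCS 2026 talk~\cite{Wil26} announces joint work with Sibgatullin, to appear, that goes beyond multitape machines. It names no model and no bound. We have not seen that work, and it may overlap with ours.

For a single $d$-dimensional tape, the exponent $d/(d+1)$ goes back to Loui~\cite{Lou81}. Shalunov~\cite{Sha25} evaluates acyclic circuits of size $s$ in space $O(\sqrt{s\log s})$. Henzinger, Pyne, and Ragavan~\cite{HPR26} obtain other tradeoffs for multitape machines when a large catalytic memory is available.

\section{A Space-Efficient Simulation of Random Access}\label{sec:main}

Each simulation below is given a \emph{cap} $t$. It either finds the answer of the machine or reports that the cap was too small. As in~\cite{HPV77,Wil25}, we try increasing caps and reuse the space. We start from $\max\{n,t_0\}$, where $t_0$ is a sufficiently large constant, and double the cap after each failure. The last cap tried is $O(t(n))$, so $t(n)$ need not be constructible.

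\subsection{A Warm-up Result}

We begin with word RAMs, where we can afford to write down addresses explicitly.

\begin{reminder}{Theorem~\ref{thm:word}}
If $t(n)\ge n$, then every language decided in time $t$ by a word RAM with word size $w$ is in $\SPACE[t^{2/3}(w+\log t)]$.
\end{reminder}

Let $r=\lceil t^{1/3}\rceil$. We simulate $r^3\ge t$ steps, divided into $P=r^2$ phases of $r$ steps each. An epoch consists of $K=r$ consecutive phases. Let $a_\tau$ be the address accessed in step $\tau$, and let the flip $f_\tau$ be the XOR of the word read and the word written. After $\tau$ steps, address $a$ holds
\begin{equation}\label{eq:wordflip}
\init(a)\oplus\bigoplus_{i\le\tau:\ a_i=a}f_i .
\end{equation}

\paragraph{The Values.} A \emph{log} consists of a state and $r^2$ slots, each holding a pair $(a,f)$ of words. It has $\beta=O(r^2w)$ bits. For a log $z$, let $\flip(z,a)$ be the XOR of $f$ over all slots of the form $(a,f)$. An all-zero slot contributes nothing.

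Let $v_0$ consist of the initial state and all-zero slots. For $p\ge1$, let $v_p$ consist of the state at the end of phase $p$ and the pairs $(a_\tau,f_\tau)$ from the start of the current epoch through the end of phase $p$. The remaining slots are zero. The strings $v_u$ with $u\in\Far(p)$ are exactly the complete logs of the epochs before the one containing phase $p$.

\paragraph{The Functions.} A guess is a list $\gamma=(c_1,\dots,c_r)$ of addresses, so $g=rw$. Let
\[
G_\gamma(z)=(\flip(z,c_1),\dots,\flip(z,c_r)),
\]
padded with zeros to $\beta$ bits. The $i$-th word of $W_{p,\gamma}$ is then the XOR of all flips applied to $c_i$ in earlier epochs.

To compute $F_{p,\gamma}(z,W)$, first set all slots of $z$ to zero if phase $p$ begins an epoch. Then do the following for $i=1,\dots,r$. If the state in $z$ is malformed or calls for an address other than $c_i$, output $0^\beta$ and stop. Otherwise execute one step, taking the word read to be
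\[
\init(c_i)\oplus W_i\oplus\flip(z,c_i),
\]
where $W_i$ is the $i$-th word of $W$. Update the state in $z$, and store the address and flip in the slot for this step. After all $r$ steps, output $z$.

Consider the arguments $(v_{p-1},W_{p,\gamma})$. By induction on $i$, if $c_1,\dots,c_{i-1}$ are the true addresses, then $z$ is the true log just before the $i$-th step of the phase. So the $i$-th test passes exactly when $c_i$ is the true address, and in that case the word read is correct by~\eqref{eq:wordflip}. The true list of addresses therefore yields $v_p$, and every other guess yields $0^\beta$. This proves~\eqref{eq:rec}.

\paragraph{Space Complexity.} The functions are computable in space $O(\beta)$. By Theorem~\ref{thm:eval}, we can compute $v_P$, which contains the final state, in space
\[
O\big(r^2w+r^2\log(rw)+r\cdot rw\big)=O\big(t^{2/3}(w+\log t)\big).
\]
This proves Theorem~\ref{thm:word}.

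\subsection{The Main Result}

We now generalize the warm-up in two ways. A log will omit the addresses, since they can be recomputed. A guess will only need to describe a superset of the cells touched. It is convenient to work in one model that includes all of our Turing machines.

\paragraph{Probe Programs.} A \emph{probe program} with $\kappa$-bit states consists of an initial state $q_0\in\bits^\kappa$ and total functions
\[
\alpha:\bits^\kappa\to\bits^\kappa,\qquad
\delta:\bits^\kappa\times\bits\to\bits^\kappa\times\bits .
\]
These may depend on the input. The program has one memory bit for each address in $\bits^\kappa$, initially zero. In step $\tau=1,2,\dots$, it reads the bit $y$ at address $a_\tau=\alpha(q_{\tau-1})$, computes $(q_\tau,y')=\delta(q_{\tau-1},y)$, and writes $y'$ at $a_\tau$. The flip of this step is $f_\tau=y\oplus y'$. After $\tau$ steps, address $a$ holds
\begin{equation}\label{eq:bitflip}
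\bigoplus_{i\le\tau:\ a_i=a}f_i .
\end{equation}

\paragraph{Covers.} An \emph{$(\ell,b,g)$-cover} of the run is a family of lists $S_\gamma$, indexed by $\gamma\in\bits^g$. Each list has $b$ addresses $S_\gamma[1],\dots,S_\gamma[b]$, with repetitions allowed. We require that, for any $\ell$ consecutive steps, some list contains every address probed in those steps. We will never store a list, and will compute its entries as needed.

\begin{theorem}\label{thm:cover}
Let $T\ge2$, $g\ge1$, $1\le\ell\le b\le T$, and $1\le\kappa\le b$. Suppose that the run of a probe program with $\kappa$-bit states has an $(\ell,b,g)$-cover. Suppose also that $q_0$, $\alpha$, $\delta$, and the map $(\gamma,k)\mapsto S_\gamma[k]$ are uniformly computable in space $O(b+g)$. Then the state $q_T$ can be computed in space
\[
O\Big(b+\frac T\ell\log T+\frac Tb\, g\Big).
\]
\end{theorem}

To prove this, we construct a guessing recurrence. Set
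\[
K=\lceil b/\ell\rceil,\qquad B=K\ell,\qquad P=\lceil T/\ell\rceil,\qquad \beta=\kappa+B .
\]
Then $K\le P$, $b\le B<2b$, and $\beta\le3b$. Phase $p$ consists of steps $(p-1)\ell+1,\dots,p\ell$, and epoch $e$ consists of steps $(e-1)B+1,\dots,eB$. Thus phase $p$ lies in epoch $\lceil p/K\rceil$.

\paragraph{The Values.} A \emph{record} is any string $z=(q,y_1,\dots,y_B)\in\bits^\beta$, where $q$ is a state and the $y_i$ are bits. To \emph{replay} $z$, run the program from state $q$ with no memory, supplying $y_1,y_2,\dots$ as the bits read. Each replayed step has an address and a flip. Let $\state(z,i)$ be the state after $i$ replayed steps. Let $\flip(z,i,a)$ be the XOR of the flips of those steps, among the first $i$, whose address is $a$. Both quantities depend only on $q,y_1,\dots,y_i$. They are computable in space $O(b+g)$, because a replay only keeps its current state and a counter.

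Let $v_0=(q_0,0^B)$. If phase $p$ lies in epoch $e$, let $v_p$ consist of the state $q_{(e-1)B}$, then the bits read in steps $(e-1)B+1,\dots,p\ell$, then zeros. Replaying $v_p$ reproduces the true run from the start of epoch $e$ through the end of phase $p$.

\paragraph{Gathering the Past.} Define $G_\gamma(z)$ to be the string whose $k$-th bit is $\flip(z,B,S_\gamma[k])$ for $k\le b$, and zero for $k>b$.

\begin{claim}\label{cl:gather}
If phase $p$ lies in epoch $e$ and $k\le b$, then the $k$-th bit of $W_{p,\gamma}$ is the bit stored at address $S_\gamma[k]$ at the start of epoch $e$.
\end{claim}

\begin{proof}
We have $\Far(p)=\{K,2K,\dots,(e-1)K\}$, and $v_{e'K}$ is the complete record of epoch $e'$. So the $k$-th bit of $W_{p,\gamma}$ is the XOR of all flips applied to $S_\gamma[k]$ in epochs $1,\dots,e-1$. Now apply~\eqref{eq:bitflip}.
\end{proof}

\paragraph{Simulating a Phase.} Suppose that phase $p$ is the $j$-th phase of its epoch, where $1\le j\le K$. On arbitrary strings $z$ and $W$, the value $F_{p,\gamma}(z,W)$ is computed as follows.
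\begin{enumerate}
\item If $j=1$ and $p>1$, replace $z$ by $(\state(z,B),0^B)$.
\item For $i=(j-1)\ell+1,\dots,j\ell$, let $a=\alpha(\state(z,i-1))$. If $a$ does not occur in $S_\gamma$, output $0^\beta$ and stop. Otherwise, let $k$ be its first position in $S_\gamma$, and set the bit $y_i$ of $z$ to $W_k\oplus\flip(z,i-1,a)$. Here $W_k$ is the $k$-th bit of $W$.
\item If some $\gamma'$ lexicographically before $\gamma$ has a list $S_{\gamma'}$ containing all $\ell$ addresses found in item~2, output $0^\beta$. Otherwise output $z$.
\end{enumerate}
In item~3, the addresses are recovered one at a time by replaying $z$.

\begin{claim}\label{cl:rec}
These strings and functions satisfy~\eqref{eq:rec}.
\end{claim}

\begin{proof}
Run the procedure on $(v_{p-1},W_{p,\gamma})$. After item~1, the record $z$ holds the true state at the start of the epoch, then the first $(j-1)\ell$ bits read in the epoch, then zeros.

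Suppose that iteration $i$ of item~2 is reached with $y_1,\dots,y_{i-1}$ correct. Then $a$ is the true address of the $i$-th step of the epoch. If $a$ occurs in $S_\gamma$, then by Claim~\ref{cl:gather}, $W_k$ is its content at the start of the epoch. The bit $\flip(z,i-1,a)$ is the change made to it since then. Hence $y_i$ is set correctly.

By induction, item~2 runs to completion if and only if $S_\gamma$ contains all addresses truly probed in phase $p$. In that case it ends with $z=v_p$. The cover provides at least one such $\gamma$, and only the first of them passes item~3. So one term in~\eqref{eq:rec} is $v_p$, and all the others are $0^\beta$.
\end{proof}

\paragraph{Space Complexity.} The functions $G_\gamma$ and $F_{p,\gamma}$ use one record, one extra guess $\gamma'$, a few counters and addresses, and the given subroutines. Thus $\Lambda=O(b+g+\log T)$. We also have $P\le2T/\ell$ and $\lceil P/K\rceil=\lceil T/B\rceil\le2T/b$. Theorem~\ref{thm:eval} therefore computes $v_P$ in the claimed space. Step $T$ lies in phase $P$, so replaying $v_P$ yields $q_T$. This proves Theorem~\ref{thm:cover}.

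\paragraph{From Machines to Probe Programs.} Let $M$ be a random-access Turing machine or a $d$-dimensional multitape Turing machine, and let $t\ge n$ be a cap. We \emph{stop} $M$ if it tries to take more than $t$ steps. We also stop it if it tries to use more than $c_M\lceil\log t\rceil$ cells of an index tape, where $c_M$ is the constant in its index-length bound. Once $M$ halts or is stopped, it takes \emph{idle} steps forever. An idle step changes no symbol and moves no head.

\begin{lemma}\label{lem:probe}
There are a constant $C$, depending only on $M$, and a probe program with $\kappa=O(\log t)$ that simulates each step of $M$, idle or not, by exactly $C$ probes. These probes touch exactly the bits of the cells scanned in that step on the non-index tapes. The program's functions are computable in space $O(\log t)$, and its state shows whether $M$ has accepted, rejected, or been stopped.
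\end{lemma}

\begin{proof}
The state holds the control state of $M$, its head positions, its index tapes, a step counter, and a constant-size buffer. An address names a tape, a cell, and a bit position within the code of a symbol. For each cell, the memory holds the XOR of the codes of its current and initial symbols. The memory is thus initially zero. The program can decode a cell by looking up its initial symbol in the input.

The first $C/2$ probes of a step read the scanned cells into the buffer and leave them unchanged. The other $C/2$ probes write the new symbols. The rest of the state is updated after the last probe. On malformed states, let $\alpha$ and $\delta$ return fixed values.
\end{proof}

\paragraph{Finishing Up.} Every probe program has a simple cover. For $\gamma=(q,y_1,\dots,y_\ell)$, let $S_\gamma$ list the $\ell$ addresses obtained by replaying $\gamma$, padded by repetition to length $b$. Any $\ell$ consecutive steps are covered by taking $q$ to be the state before them and the $y_i$ to be the bits they read. This is an $(\ell,b,\kappa+\ell)$-cover, and its entries are computable by replay.

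Apply this to the program of Lemma~\ref{lem:probe}, with
\[
T=Ct,\qquad L=\lceil\log T\rceil,\qquad
\ell=\lceil(TL^2)^{1/3}\rceil,\qquad b=\lceil(T^2L)^{1/3}\rceil .
\]
For $t\ge t_0$ we have $\kappa\le\ell\le b\le T$, and so $g\le2\ell$. By Theorem~\ref{thm:cover}, the outcome of $M$ under the cap $t$ can be found in space
\[
O\Big(b+\frac{TL}{\ell}+\frac{T\ell}{b}\Big)=O\big((t^2\log t)^{1/3}\big).
\]
This proves Theorem~\ref{thm:main}.

\subsection{Machines That Rarely Jump}

Between two jumps, each head stays within an interval, and an interval has a short description.

\begin{reminder}{Theorem~\ref{thm:jumps}}
If $t(n)\ge n$, then every language decided by a random-access Turing machine in time $t(n)$ with at most $J(n)$ jumps is in $\SPACE[\sqrt{t\log t}+(tJ\log^2t)^{1/3}]$.
\end{reminder}

\begin{proof}
First suppose that we have caps $t$ and $J$, with $1\le J\le t$. We make two changes to the program of Lemma~\ref{lem:probe}. It stops $M$ if $M$ attempts more than $J$ jumps. It also inserts $D=\lceil t/J\rceil$ idle steps after every jump, which do not count against $t$. These changes need $O(\log t)$ more bits of state. The outcome is known after $t+JD\le3t$ steps, so we take $T=3Ct$.

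Any $\ell$ consecutive probes belong to at most $\ell$ consecutive steps, and these include at most $\ell/D+1$ jumps. Cutting after each jump leaves at most $h=\lfloor\ell/D\rfloor+2$ stretches. During a stretch, each head scans an interval with no more cells than the stretch has steps.

Let $\gamma$ specify $h$ possibly empty intervals on each tape. With $L=\lceil\log t\rceil$, this takes
\[
g=O(hL)=O\big((\ell J/t+1)L\big)
\]
bits. Let $S_\gamma$ list the addresses of all bits in these intervals, truncated or padded to length $b$. The intervals actually scanned have at most $C\ell$ bits in total, so we have a cover whenever $b\ge C\ell$. Its entries are computable by scanning $\gamma$ with a few counters.

Set
\[
s=s(t,J)=\lceil(tL)^{1/2}\rceil+\lceil(tJL^2)^{1/3}\rceil,\qquad
\ell=\lceil tL/s\rceil,\qquad b=Cs .
\]
Since $s^2\ge tL$, we have $\ell\le s$. For $t\ge t_0$, we also have $\kappa\le b\le T$ and $\ell\le2tL/s$. Theorem~\ref{thm:cover} gives space
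\[
O\Big(s+\frac{tL}{\ell}+\frac{\ell JL}{s}+\frac{tL}{s}\Big)
=O\Big(s+\frac{tJL^2}{s^2}\Big)=O(s).
\]

It remains to find the caps. For each budget $\sigma=1,2,4,\dots$, try all pairs $(t,J)$ of powers of two with $t\ge\max\{n,t_0\}$, $J\le t$, and $s(t,J)\le\sigma$. There are finitely many such pairs, and each trial uses space $O(\sigma)$. A trial in which $M$ is not stopped gives the correct answer. Rounding the true time bound and number of jumps up to powers of two gives a successful pair, whose value $s(t,J)$ is within a constant factor of the claimed bound.
\end{proof}

\subsection{Extension to Higher Dimensional Tapes}

In $\ell$ steps, a head on a $d$-dimensional tape can reach about $\ell^d$ cells. A rough description of its path confines it to a much smaller tube.

\begin{reminder}{Theorem~\ref{thm:dim}}
Fix $d\ge1$. If $t(n)\ge n$, then every language decided in time $t$ by a multitape Turing machine with $d$-dimensional tapes is in $\SPACE[(t^{2d-1}\log^d t)^{1/(3d-1)}]$.
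\end{reminder}

\begin{proof}
Use the program of Lemma~\ref{lem:probe}, and set
\[
T=Ct,\qquad L=\lceil\log t\rceil,\qquad c=\lceil(t/L)^{1/(3d-1)}\rceil,\qquad \ell=c^dL .
\]
Partition each tape into cubes of side $c$, indexed by $\mathbb Z^d$. Call two cubes \emph{close} if their indices differ by at most one in every coordinate.

Any $\ell$ consecutive probes lie within $\ell$ consecutive steps of the machine. Sample each head at the first of these steps and at every $c$-th step after it, and note the cube it is in. This gives $\ell/c$ samples per head. A head moves by at most one in each coordinate per step. Hence successive sampled cubes are close, and every scanned cell lies in a cube close to a sampled one.

For each head, let $\gamma$ give the index of the first sampled cube, followed by the successive differences in $\{-1,0,1\}^d$. Then $g=O(L+\ell/c)=O(c^{d-1}L)$. Let $S_\gamma$ list the addresses of all bits in all cubes close to a cube named by $\gamma$. Out-of-range addresses are replaced by a fixed one, and a malformed $\gamma$ receives a fixed list. After padding, each list has length
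\[
b=C\cdot3^d\cdot c^d\cdot(\ell/c)=C\,3^dc^{2d-1}L .
\]
This is an $(\ell,b,g)$-cover. Its entries are computable in space $O(\log t)$ by summing differences. For $t\ge t_0$, we have $\max\{\kappa,\ell\}\le b\le T$.

Both $(T/\ell)\log T$ and $(T/b)g$ are $O(t/c^d)$. By the choice of $c$, we have $t/c^d\le c^{2d-1}L$. So Theorem~\ref{thm:cover} gives space
\[
O(c^{2d-1}L)=O\big((t^{2d-1}\log^dt)^{1/(3d-1)}\big). \qedhere
\]
\end{proof}

\section{Some Consequences}\label{sec:cons}

The lower bounds follow the argument of~\cite[Section~4]{Wil25}, which rests on the space hierarchy theorem.

\begin{theorem}[\cite{SHL65}]\label{thm:hier}
If $s(n)\ge n$ is space constructible and $s'=o(s)$, then $\SPACE[s]\not\subseteq\SPACE[s']$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:lb}]
Replacing $t$ by $\max\{t,n\}$ preserves both hypotheses, so assume $t\ge n$. If $t=o(s^{3/2}/\sqrt{\log s})$, then $(t^2\log t)^{1/3}=o(s)$. The first statement now follows from Theorems~\ref{thm:main} and~\ref{thm:hier}.

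If $t=o((s/\log s)^{3/2})$, then $t^{2/3}\log s=o(s)$. By Theorem~\ref{thm:word}, every language decided in time $O(t)$ with word size $O(\log s)$ is in $\SPACE[t^{2/3}\log s]$. Apply Theorem~\ref{thm:hier} again.
\end{proof}

For an explicit example, consider the problem of deciding, given $\langle M,x,1^k\rangle$, whether the Turing machine $M$ accepts $x$ within $k$ tape cells. Every language in $\SPACE[n]$ reduces to it in linear time, by writing down a fixed machine and $O(n)$ padding symbols. So for every $\eps>0$, no word RAM with logarithmic word size solves it in time $O(n^{3/2-\eps})$.

\subsection{Subexponential Size Branching Programs for Cyclic Circuits}\label{sec:bp}

A \emph{cyclic circuit} of size $s$ is a directed graph on $s$ nodes, possibly with cycles, in which one node is the output. Each node is a literal, or an AND or OR gate with two incoming edges. The circuit is evaluated as a least fixed point: all gates start at $0$, and a gate switches to $1$ once its inputs require it. The obvious unrolling into an acyclic circuit has size $\Theta(s^2)$, for which a square-root simulation saves nothing.

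\begin{proof}[Proof of Corollary~\ref{cor:bp}]
The circuit and an assignment to its variables have a description of length $O(s\log s)$. A word RAM with logarithmic word size can evaluate the circuit in time linear in this length. It builds the lists of outgoing edges and keeps a queue of nodes that have become $1$, so that each edge is processed at most once.

By Theorem~\ref{thm:word}, evaluation takes space $s^{2/3}\poly(\log s)$. Now fix the part of the input that describes the circuit. The configurations of the simulator form a branching program of the required size on the remaining input bits.
\end{proof}

\section{Discussion}\label{sec:disc}

Tape locality turns out not to be needed for simulating time in polynomially less space. In Theorem~\ref{thm:cover}, locality only shortens the guess, and this moves the exponent from $2/3$ toward $1/2$. Three questions remain open.

\medskip\noindent{\bf Can the multitape bound be improved?} Theorem~\ref{thm:cover} cannot do it. Since $\ell\le b$, its first two terms already sum to at least $\sqrt{T\log T}$. A concrete test case is a multitape machine that runs in time $n^2/\log n$ and space $n$. Direct simulation and Williams's simulation both use linear space on it, and we do not know how to use $o(n)$.

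\medskip\noindent{\bf Is $2/3$ the right exponent for random access?} Suppose that a family of lists must cover every set of $\ell$ cells out of some $2b$ cells. Then $2^g\ge\binom{2b}{\ell}/\binom b\ell\ge2^\ell$. The product of the three terms in Theorem~\ref{thm:cover} is then at least $T^2\log T$, so one of them is at least $(T^2\log T)^{1/3}$. This limits only our use of covers. It is not a lower bound on the space needed to simulate a RAM.

\medskip\noindent{\bf Can the simulation be made faster?} Our algorithm enumerates all guesses and evaluates low-degree extensions by exhaustive summation. We have no better bound on its running time than exponential in its space. Can a polynomial saving in space be obtained in, say, time $2^{t^{1/4}}$?

\appendix

\section{Appendix: Evaluating a Guessing Recurrence}\label{app}

Here we prove Theorem~\ref{thm:eval}. The encoding, the interpolation identity, and the shared registers are those of Cook and Mertz~\cite{CM24}; see also~\cite{Gol24} and~\cite[Appendix~A]{Wil25}. The placement of the guess loop follows~\cite{Ope26}.

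\paragraph{Encoding.} Let $\rho=\lceil\log\beta\rceil$ and $m=\lceil\beta/\rho\rceil$. Let $\F$ be the field with $2^{2\rho+2}$ elements, represented by polynomials over $\F_2$ modulo an irreducible polynomial. Exhaustive search finds such a polynomial in space $O(\rho)$, and field arithmetic takes space $O(\rho)$. Let $H\subseteq\F$ consist of the $2^\rho$ polynomials of degree less than $\rho$.

For $z\in\bits^\beta$, define $\Enc(z)\in H^m$ by padding $z$ with zeros and reading each group of $\rho$ bits as a list of coefficients. This map is injective, and
\begin{equation}\label{eq:add}
\Enc(z\oplus z')=\Enc(z)+\Enc(z').
\end{equation}
A vector in $\F^m$ occupies $m(2\rho+2)=O(\beta)$ bits.

\paragraph{Low-Degree Extensions.} For $h\in H$, let $\chi_h(\xi)=\prod_{h'\in H\setminus\{h\}}(\xi-h')/(h-h')$. On $H$, this polynomial is the indicator of $h$. Let $f$ map $k\in\{1,2\}$ strings of $\beta$ bits to one such string. Define $\widetilde f:\F^{km}\to\F^m$ by
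\[
\widetilde f(\xi_1,\dots,\xi_{km})=\sum_{z\in(\bits^\beta)^k}\Enc(f(z))\prod_{i=1}^{km}\chi_{\Enc(z)_i}(\xi_i),
\]
where $\Enc$ is applied to each of the $k$ strings in $z$. Then $\widetilde f(\Enc(z))=\Enc(f(z))$. Since $m\le\beta\le2^\rho$, each coordinate of $\widetilde f$ has total degree at most $2m(2^\rho-1)<|\F|-1$.

If $f$ is computable in space $\Lambda$, then we can add $\widetilde f(\xi)$ to a register using $O(\Lambda+\beta)$ scratch space and read-only access to $\xi$. To do so, enumerate $z$ and add the terms one at a time.

For all $A,V\in\F^{km}$, we have
\begin{equation}\label{eq:interp}
\sum_{\lambda\in\F^*}\widetilde f(\lambda A+V)=\widetilde f(V).
\end{equation}
Indeed, each coordinate of $\widetilde f(\lambda A+V)$ is a polynomial in $\lambda$ of degree less than $|\F|-1$, and its constant term is the corresponding coordinate of $\widetilde f(V)$. The sum $\sum_{\lambda\in\F^*}\lambda^i$ vanishes for $0<i<|\F|-1$. For $i=0$ it equals $|\F|-1$, which is $1$ in characteristic two.

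\paragraph{The Procedure.} There are three global registers, each holding a vector in $\F^m$. In a call \textsc{Add}$(p,Z)$, the argument $Z$ names one of them. The names $X$ and $Y$ refer to the other two, in a fixed order. The subroutine \textsc{Gather} uses the names of its caller.

\begin{framed}
\noindent\textsc{Add}$(p,Z)$:\\
\hspace*{1em}If $p=0$, set $Z\leftarrow Z+\Enc(v_0)$ and return.\\
\hspace*{1em}For each $\lambda\in\F^*$:\\
\hspace*{2em}(a) Set $X\leftarrow\lambda X$ and $Y\leftarrow\lambda Y$. Call \textsc{Add}$(p-1,X)$.\\
\hspace*{2em}(b) For each $\gamma\in\bits^g$:\\
\hspace*{4.5em}Call \textsc{Gather}$(p,\gamma)$. Set $Z\leftarrow Z+\widetilde F_{p,\gamma}(X,Y)$. Call \textsc{Gather}$(p,\gamma)$.\\
\hspace*{2em}(c) Call \textsc{Add}$(p-1,X)$. Set $X\leftarrow\lambda^{-1}X$ and $Y\leftarrow\lambda^{-1}Y$.

\medskip
\noindent\textsc{Gather}$(p,\gamma)$:\\
\hspace*{1em}For each $u\in\Far(p)$ and each $\mu\in\F^*$:\\
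\hspace*{2em}Set $X\leftarrow\mu X$. Call \textsc{Add}$(u,X)$.\\
\hspace*{2em}Set $Y\leftarrow Y+\widetilde G_\gamma(X)$.\\
\hspace*{2em}Call \textsc{Add}$(u,X)$. Set $X\leftarrow\mu^{-1}X$.
\end{framed}

\begin{claim}
For all initial contents of the registers, \textsc{Add}$(p,Z)$ adds $\Enc(v_p)$ to $Z$ and returns the other two registers to their initial contents.
\end{claim}

\begin{proof}
We use induction on $p$. The case $p=0$ is immediate. Let $p\ge1$, and note that every recursive call has a smaller first argument.

Suppose that \textsc{Gather}$(p,\gamma)$ starts with $X=A$. The iteration for $(u,\mu)$ adds $\widetilde G_\gamma(\mu A+\Enc(v_u))$ to $Y$. It then restores $X$, because adding $\Enc(v_u)$ twice has no effect in characteristic two. By~\eqref{eq:interp}, the iterations for a fixed $u$ add a total of $\Enc(G_\gamma(v_u))$. By~\eqref{eq:add}, the whole subroutine adds $\Enc(W_{p,\gamma})$ to $Y$. It leaves $X$ and $Z$ as it found them.

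Now suppose that \textsc{Add}$(p,Z)$ starts with $X=A$ and $Y=A'$. After (a), we have $X=\lambda A+\Enc(v_{p-1})$ and $Y=\lambda A'$. In each iteration of (b), the first call to \textsc{Gather} adds $\Enc(W_{p,\gamma})$ to $Y$, and the second removes it. Line (c) restores $X=A$ and $Y=A'$. The total added to $Z$ is therefore
\[
\sum_{\lambda\in\F^*}\sum_{\gamma}\widetilde F_{p,\gamma}\big(\lambda A+\Enc(v_{p-1}),\ \lambda A'+\Enc(W_{p,\gamma})\big).
\]
Exchange the two sums and apply~\eqref{eq:interp} for each $\gamma$. The result is $\sum_\gamma\Enc(F_{p,\gamma}(v_{p-1},W_{p,\gamma}))$, which equals $\Enc(v_p)$ by~\eqref{eq:add} and~\eqref{eq:rec}.
\end{proof}

To compute $v_P$, set all registers to zero, call \textsc{Add}$(P,Z)$, and decode $Z$.

\paragraph{Space Complexity.} The registers take $O(\beta)$ bits. The computations of $v_0$, $\widetilde F_{p,\gamma}$, and $\widetilde G_\gamma$ make no recursive calls, so they can all share one scratch area of $O(\Lambda+\beta)$ bits. Everything else is kept on two stacks.

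The \emph{control stack} has one frame for each active call to \textsc{Add}. A frame holds $p$, the name of the target register, $\lambda$, a return point, and the variables $u$ and $\mu$ of \textsc{Gather}. This is $O(\log(\beta P))$ bits. Since $p$ decreases with each nested call, there are at most $P+1$ frames.

The \emph{guess stack} holds the counters $\gamma$. A call pushes its counter when it enters (b) and pops it when it leaves (b). In particular, it holds no guess during the calls in (a) and (c).

The quantity $\lceil p/K\rceil$ never increases along the chain of active calls. If an active call with argument $p$ holds a guess and is not the innermost call, then the next call has an argument $u\in\Far(p)$. For such $u$, we have $\lceil u/K\rceil=u/K<\lceil p/K\rceil$. So the active calls that hold guesses have distinct values of $\lceil p/K\rceil$, all between $1$ and $\lceil P/K\rceil$. The guess stack therefore never exceeds $\lceil P/K\rceil g$ bits.

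Adding the space for the registers, the scratch area, and the two stacks gives
\[
O\big(\Lambda+\beta+P\log(\beta P)+\lceil P/K\rceil\,g\big),
\]
which proves Theorem~\ref{thm:eval}.

\end{document}
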